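\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\nn}{{\mathfrak n}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Real Curves of Any Genus in Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sottile proved that the parameterized rational curves in a Grassmannian
subject to Schubert conditions of codimension one can all be real, and he
asked about arbitrary Schubert conditions. We show that the answer is the
same, and that it remains so for curves of every genus once the degree is
large. For subbundles of a suitable vector bundle, no bound on the degree is
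needed, one choice of data serves for all problems, and the real numbers may
be replaced by any large field or any sufficiently big finite field.
\end{abstract}

\maketitle

\section*{Introduction}

An enumerative problem is \emph{fully real} if, for some real choice of its
data, it has the general number of complex solutions and all are real. The
study of this property goes back to Fulton~\cite{Fu}. Vakil~\cite{Va} proved
that every classical Schubert problem on a Grassmannian is fully real, and
Mukhin, Tarasov, and Varchenko~\cite{MTV} showed that real osculating flags
always serve as the data. Sottile~\cite{So} proved full reality for rational
curves in a Grassmannian when the conditions have codimension one, noted that
two of them may be arbitrary, and posed the general case as a problem. It is
repeated in~\cite{So2}, and by Belkale~\cite{Be}, who adds the $p$-adic
version. We solve both versions and extend the results to every genus.

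These problems are counted by quantum cohomology~\cite{Ber} and by the
formula of Vafa and Intriligator~\cite{BDW,Ho,MO}. In genus zero they are
known to be transverse in every characteristic~\cite{Be}, and those with
three conditions are equivalent to problems on two-step flag
varieties~\cite{BKT}, for which Coskun~\cite{Co} has degenerations like
Vakil's. Our proof uses no Littlewood--Richardson rule. We construct data
over $\ZZ((t_1))\cdots((t_r))$ for which the solutions stay distinct in every
characteristic. Minkowski's theorem on unramified number fields then forces
each solution to be rational.

\section{Statement of results}

Let $m,p\geq1$ and $n:=m+p$, and let ${\bf G}$ be the Grassmannian of
$p$-planes in $n$-space. A complete flag $F$ and a subset
$\alpha=\{\alpha_1<\cdots<\alpha_p\}$ of $\{1,\dots,n\}$ define a Schubert
variety
$$
 \Omega_\alpha F:=\{P\in{\bf G}\mid \dim P\cap F_{\alpha_a}\geq a
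 \text{ for all }a\}
$$
of dimension $|\alpha|:=\sum_a(\alpha_a-a)$, with open cell
$\Omega^\circ_\alpha F$. The condition $\alpha$ is \emph{nontrivial} if
$|\alpha|<mp$.

A \emph{flagged bundle} consists of a smooth projective geometrically
connected curve $\Sigma$ of genus $g$, distinct points $x_1,\dots,x_k$, a
vector bundle $E$ of rank $n$, and a complete flag $F^i$ in each fibre
$E_{x_i}$. A \emph{solution} of the \emph{problem}
$(q;\alpha^1,\dots,\alpha^k)$ is a subbundle $S\subset E$ of rank $p$ and
degree $-q$ with $S_{x_i}\in\Omega_{\alpha^i}F^i$ for all $i$. When $E$ is
trivial, the solutions are maps $\Sigma\to{\bf G}$ of degree $q$. The
expected dimension of the scheme of solutions is
$$
 \chi\ :=\ nq+p\deg E+mp(1-g)-\sum_i(mp-|\alpha^i|)\,.
$$
When $\chi=0$, let $\delta=\delta(q;\alpha^1,\dots,\alpha^k)$ be the number
of solutions for a general complex flagged bundle of the given genus, rank,
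and degree. This is the Vafa--Intriligator number; see~\cite{Ho,Go}.

\begin{thm}\label{thm:maps}
Given $g,m,p$, there is an integer $q_0$, equal to $0$ when $g=0$, with the
following property. Suppose $q\geq q_0$ and
$\sum_i(mp-|\alpha^i|)=nq+mp(1-g)$. Then there are a smooth real curve
$\Sigma$ of genus $g$, real points $x_1,\dots,x_k$, and real flags
$F^1,\dots,F^k$ such that exactly $\delta$ complex maps
$M\colon\Sigma\to{\bf G}$ of degree $q$ satisfy
$M(x_i)\in\Omega_{\alpha^i}F^i$ for all $i$. Each is real and has
multiplicity one.
\end{thm}

The main theorem of~\cite{So} is the case where $g=0$ and every
$|\alpha^i|=mp-1$. In positive genus some bound on $q$ is necessary. For
${\bf G}=\PP^1$, $g=q=1$, and two point conditions, we have $\delta=2$, but
there are no maps of degree one. The bound disappears if we may also choose
the bundle.

A field $K$ is \emph{large}~\cite{Po} if every smooth $K$-curve with a
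rational point has infinitely many. Examples are $\RR$, the $p$-adic fields,
and all fields of Laurent series.

\begin{thm}\label{thm:bundles}
Fix $g$, $k$, $n$, and $\deg E$. Let $K$ be a large field, or a finite field
with sufficiently many elements. There is a flagged bundle over $K$ for which
every problem with $\chi=0$, of any rank $p$, has exactly $\delta$ solutions
over $\overline K$, each defined over $K$ and of multiplicity one. If
$g=\deg E=0$, then $E$ is trivial.
\end{thm}

This contains the case $g=0$ of Theorem~\ref{thm:maps}, for which Section~5
gives explicit data.

\section{Subbundles and Higgs fields}

Write $\nn(F)$ for the space of endomorphisms sending each $F_j$ into
$F_{j-1}$. A \emph{Higgs field} on a flagged bundle is a section $\phi$ of
$\operatorname{End}E\otimes\omega_\Sigma(x_1+\cdots+x_k)$ whose residue at
$x_i$ lies in $\nn(F^i)$. A flagged bundle over a ring is \emph{good} if no
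geometric fibre has a nonzero Higgs field with $\phi^2=0$. This is an open
condition, since such fields, up to scalars, form a projective scheme over
the base. It weakens Laumon's notion of a very stable bundle~\cite{La}, and
the next lemma is the standard use of that notion.

Let $S$ be a solution whose fibres lie in the open cells. Let
$\TT\subset{\mathcal Hom}(S,E/S)$ be the sheaf of sections whose value at
each $x_i$ is tangent to the cell.

\begin{lemma}\label{lem:tangent}
The sheaf $\TT$ has Euler characteristic $\chi$.
\begin{enumerate}
\item[(i)] If $H^1(\TT)=0$, then in any deformation of the flagged bundle the
scheme of solutions is smooth over the base at $S$, of relative dimension
$\chi$.
\item[(ii)] Otherwise, some nonzero Higgs field kills $S$ and has image in
$S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is Riemann--Roch. If $H^1(\TT)=0$, then
$H^1({\mathcal Hom}(S,E/S))=0$, so the scheme of subbundles is smooth over
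the base at $S$. Moreover, evaluation at the $x_i$ is transverse to the
product of the cells. This gives (i), even for a nodal curve.

By Serre duality, $H^1(\TT)^*$ consists of the maps
$E/S\to S\otimes\omega_\Sigma(\sum x_i)$ whose residues annihilate the
tangent spaces of the cells. Each tangent space is the image of the Borel
subalgebra of $F^i$, whose annihilator under the trace form is $\nn(F^i)$.
This gives (ii).
\end{proof}

When $\chi=0$, call a solution \emph{nondegenerate} if it lies in the open
cells and $H^1(\TT)=0$.

\begin{prop}\label{prop:etale}
For a good flagged bundle over a Noetherian ring $R$, a problem with $\chi<0$
has no solutions. If $\chi=0$, then all solutions are nondegenerate, and they
form a finite \'etale scheme over $R$.
\end{prop}

\begin{proof}
The field in Lemma~\ref{lem:tangent}(ii) has square zero. So for any
subbundle in a geometric fibre, the problem given by its own degree and cells
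has $H^1(\TT)=0$, and hence $\chi\geq0$. Passing to a smaller cell lowers
$\chi$. This proves everything except finiteness, for which we check the
valuative criterion.

At $x_i$ take a coordinate $z$ and a frame $e_1,\dots,e_n$ adapted to $F^i$.
Give $z^ce_j$ the weight $j-nc$. A subbundle with fibre in
$\Omega^\circ_\beta F^i$ has a frame whose $a$th vector is $e_{\beta_a}$ plus
terms of smaller weight. Its Pl\"ucker vector therefore has a unique term of
greatest weight, a multiple of
$e_\beta:=e_{\beta_1}\wedge\cdots\wedge e_{\beta_p}$.

Take a solution over the fraction field of a discrete valuation ring. Its
saturation over that ring is locally free, and restricts to a subsheaf $S_0$
of degree $-q$ on the geometric special fibre. Let $S$ be the subbundle
generated by $S_0$, and let $\beta^i$ index its cells. Let $\ell$ be the
length of $S/S_0$ and $\ell_i$ its length at $x_i$. The leading term of the
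Pl\"ucker vector at $x_i$ is $e_{\alpha^i}$ on the generic fibre and
$z^{\ell_i}e_{\beta^i}$ on the special fibre. Hence
$|\beta^i|-n\ell_i\leq|\alpha^i|$, with equality only if $\ell_i=0$ and
$\beta^i=\alpha^i$. The expected dimension for $S$ is
$$
 \sum_i\bigl(|\beta^i|-n\ell_i-|\alpha^i|\bigr)
 -n\Bigl(\ell-\sum_i\ell_i\Bigr).
$$
As this is nonnegative, $\ell=0$ and the solution extends.
\end{proof}

Complex flagged bundles with given invariants form an irreducible stack. So
each good one has exactly $\delta$ solutions. By
Lemma~\ref{lem:tangent}(i), no complex flagged bundle has more than $\delta$
nondegenerate solutions.

\section{Proof of Theorem~\ref{thm:bundles}}

Set $R_0:=\ZZ$ and $R_r:=R_{r-1}((t_r))$. We deduce
Theorem~\ref{thm:bundles} from two statements about these rings.

\begin{thm}\label{thm:good}
For all $g,k,n$ there is a good flagged bundle over $R_{n+1}$ with trivial
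determinant.
\end{thm}

\begin{thm}\label{thm:split}
Every finite \'etale scheme over $R_r$ is a disjoint union of copies of
$\Spec R_r$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:bundles}]
Take a good flagged bundle over $R_{n+1}$ with one extra marked point $y$.
The flag at $y$ determines a chain of bundles
\begin{equation}\label{eq:chain}
 \cdots\subset E_{j-1}\subset E_j\subset\cdots,\qquad
 \deg E_j=j,\qquad E_{j-n}=E_j(-y),
\end{equation}
with $E_0=E$. Let $z$ be a coordinate at $y$. If a Higgs field $\phi$ on one
member of the chain is regular at $y$, then $z\phi/dz$ sends every $E_j$ into
$E_{j-1}$, so $\phi$ is a Higgs field on $E$. Thus each $E_j$, with no flag
at $y$, is good. This provides every degree.

There are finitely many problems with $\chi=0$. By
Proposition~\ref{prop:etale} and Theorem~\ref{thm:split}, each has a solution
scheme that is a disjoint union of sections. The flagged bundle, its
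goodness, and these decompositions descend to a finitely generated subring
$R'\subset R_{n+1}$. As $R'$ has a complex point, the number of sections is
$\delta$. It remains to find a homomorphism $R'\to K$.

There is a homomorphism $R'\to K((t_1))\cdots((t_{n+1}))$. A large field $K$
is existentially closed in $K((t))$: a finite system of polynomial equations
over $K$ with a solution in $K((t))$ has one in $K$
\cite[Proposition~1.1]{Po}. Applying this $n+1$ times settles the case of
large $K$. If infinitely many finite fields received no homomorphism from
$R'$, then neither would a nonprincipal ultraproduct of them. But such an
ultraproduct is pseudo-algebraically closed~\cite{Ax}, hence large.

Finally, a nontrivial bundle of degree $0$ on $\PP^1$ has summands $\OO(a)$
and $\OO(b)$ with $a\geq b+2$. A nonzero map $\OO(b)\to\OO(a)\otimes\omega$
shows that it is not good.
\end{proof}

The next argument is a known one for arithmetic surfaces; compare~\cite{Ih}.

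\begin{proof}[Proof of Theorem~\ref{thm:split}]
For $r=0$ this is Minkowski's theorem. Let $R=R_{r-1}$ and $t=t_r$. The rings
$R_j$ are regular Noetherian domains of characteristic zero in which no prime
number is invertible. Let $Y$ be a connected Galois \'etale cover of
$\Spec R((t))$, with ramification index $\nu$ over the divisor $t=0$ of
$\Spec R[[t]]$. The ramification is tame, since this divisor has a function
field of characteristic zero.

Put $\tau^\nu=t$. By Abhyankar's lemma and purity of the branch locus, the
pullback of $Y$ to $R((\tau))$ extends to a finite \'etale cover of
$\Spec R[[\tau]]$. This cover is trivial modulo $\tau$ by induction, and
hence trivial. We obtain a map $\Spec R((\tau))\to Y$. Its source is integral
of degree $\nu$ over $R((t))$, while $Y$ is normal of degree at least $\nu$.
So the map is an isomorphism. Then $R((\tau))$ is \'etale over $R((t))$, so
$\nu$ is a unit and $\nu=1$.
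\end{proof}

For Theorem~\ref{thm:good} we use the following principle. Let $R$ be
Noetherian. A nonempty scheme of finite type over $R((t))$ has a point over
the fraction field of a complete discrete valuation ring $\OO$, where $\OO$
is an $R[[t]]$-algebra in which $t$ is a nonzero nonunit. This follows
from~\cite[7.1.7]{EGA}, since $t$ lies in every maximal ideal of $R[[t]]$.
Choosing such a point is called \emph{letting $t\to0$}. A bar denotes
reduction to the residue field of $\OO$, which is an $R$-algebra.

Let $e_1,\dots,e_n$ be the standard basis. Let $W_n$ be the $n\times n$
matrix with $1$ on the diagonal, $-t_{n-1}$ just below it, and $0$ elsewhere.
Define $h_1:=(1)$ and
$$
 h_n:=\diag(1,h_{n-1})\,W_n\ \in\ SL_n(R_{n-1}).
$$
Let $H_n$ be the flag spanned by the successive columns of $h_n$.

Let $N$ send $e_{n-1}$ to $e_n$ and kill the other basis vectors. For a
matrix $C$ with zero diagonal, write $C_+$ and $C_-$ for its upper and lower
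triangular parts. A superscript $\flat$ deletes the last two rows and columns
of a matrix, or the last two entries of a vector. Call $C$ \emph{special} if
it has zero diagonal and one of the following holds.
\begin{enumerate}
\item[(I)] For some scalar $c$, both $A:=C_++cN$ and $B:=C_--cN$ have square
zero.
\item[(II)] $CN=NC=0$, and both $C_+^\flat$ and $C_-^\flat$ have square zero.
\end{enumerate}
Theorem~\ref{thm:good} needs only case (I) with $c=0$. The rest is for
Section~4.

If a special matrix has entries in $\OO$, then its reduction is special. This
is clear unless (I) holds with $c\notin\OO$. In that case, dividing
$A^2=B^2=0$ by $c$ shows that $\overline C_\pm$ anticommute with $N$. So
column $n$ and row $n-1$ of $\overline C$ vanish. Also
$(C_\pm^\flat)^2=0$, since $A$ and $B$ are block triangular. Thus
$\overline C$ satisfies (II).

\begin{lemma}\label{lem:three}
Let $n\geq2$. Over any field that is an $R_{n-1}$-algebra, $\nn(H_n)$
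contains no nonzero special matrix.
\end{lemma}

\begin{proof}
Suppose $C$ is one, and let $t:=t_{n-1}\to0$. Let $f_1=e_1,f_2,\dots,f_n$ be
the columns of $\diag(1,h_{n-1})$. In this basis, $C$ has matrix
$(c_{ij})=W_nUW_n^{-1}$ with $U$ strictly upper triangular. So $(c_{ij})W_n$
is upper triangular. With $\lambda_i:=c_{ii}$, this says that
\begin{equation}\label{eq:lower}
 c_{ij}=t^{i-j}\lambda_i\qquad(j\leq i).
\end{equation}
A prime deletes the first row and column of a matrix. Thus $C'$ acts on the
span of $f_2,\dots,f_n$, and~\eqref{eq:lower} gives
$$
 a:=Ce_1=t\,C'f_2\,.
$$

If $C'=0$, then the image of $C$ is spanned by $e_1$. This is impossible:
the image lies in the hyperplane of $H_n$, while $h_n^{-1}e_1$ has last entry
$t^{n-1}\neq0$. This settles the case $n=2$. For $n\geq3$, scale $C$ so that
$C'$ is integral and $\overline{C'}\neq0$. Both $C'$ and $\overline{C'}$ are
special. By~\eqref{eq:lower}, $\overline{C'}$ is upper triangular in the
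basis $\bar f_2,\dots,\bar f_n$. By induction it does not lie in
$\nn(H_{n-1})$, so there is a least $i\geq2$ with $\bar\lambda_i\neq0$.

By Hensel's lemma there is an idempotent $\theta\in\OO[C'^2]$ such that $C'$
is invertible on its image and $\overline{C'}$ is nilpotent on the reduction
of its kernel.

\smallskip\noindent{\bf Claim:}
Some multiple $w$ of $\theta a$ is integral and reduces to an eigenvector of
$\overline{C'}$ with eigenvalue $\bar\lambda_i$.
\smallskip

Put $y_j:=\sigma t^j\theta f_j$ for $j\geq2$, where the scalar $\sigma$ makes
these vectors integral and not all zero after reduction.
By~\eqref{eq:lower},
$$
 C'y_j=\sum_{l\geq j}\lambda_l\,y_l+\sum_{2\leq l<j}t^{j-l}c_{lj}\,y_l\,.
$$
No power of $\overline{C'}$ kills $\bar f_i$, so
$\overline{\theta f_i}\neq0$. Hence $\sigma t^i\in\OO$, and $\bar y_l=0$ for
$l>i$. Since $\bar\lambda_l=0$ for $l<i$, we get
$\overline{C'}\bar y_j=\bar\lambda_i\bar y_i$ for all $j\leq i$. As $C'$ is
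invertible on the image of $\theta$, it follows that
$\bar y_2=\cdots=\bar y_i\neq0$. So $w:=C'y_2=\sigma t\,\theta a$ proves the
claim.

Now observe two facts about matrices with $X^2=Y^2=0$. First, $(X+Y)^2$
commutes with $Y$. Second, $Y$ kills no eigenvector of $X+Y$ with nonzero
eigenvalue, as that would be such an eigenvector of $X$.

In case (I), $B^2=0$ gives $B'a=0$, so $B'w=0$ by the first fact. If
$c\in\OO$, we may reduce this equation, and it contradicts the second fact.

In the remaining cases $\overline{C'}$ satisfies (II). Put
$X:=(C'_+)^\flat$ and $Y:=(C'_-)^\flat$. The eigenvector $\bar w$ lies in
$\ker N$ and is not a multiple of $e_n$. So $\bar w^\flat$ is an eigenvector
of $\overline X+\overline Y$ with eigenvalue $\bar\lambda_i$, and it suffices
to show that $Yw^\flat=0$. In case (I) this follows from $B'w=0$, since $B'$
is lower triangular. In case (II), we have $a\in\ker N$ and $Ya^\flat=0$, and
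on $\ker N$ the map $\flat$ intertwines $C'$ with $X+Y$. The first fact again
gives $Yw^\flat=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
Forgetting a marked point preserves goodness, so assume $k\geq3$. Choose a
connected trivalent graph of genus $g$ with $k$ legs. For each vertex take a
copy of $\PP^1$ with the trivial bundle, and assign its three half-edges to
$0,1,\infty$. Fix an antidiagonal $J\in SL_n(\ZZ)$. Give a half-edge $\eta$
the frame $h_\eta=I$, $h_n$, or $J$ according as it lies at $0$, $1$, or
$\infty$. On the legs, these frames define the flags. Put
$$
 D:=\diag(t_n^{n-1},t_n^{n-3},\dots,t_n^{1-n}).
$$
For each edge $(\eta,\eta')$, glue the two points, and glue the fibres by
$h_{\eta'}J^{-1}Dh_\eta^{-1}$. This gives an $SL_n$-bundle with flags on a
nodal curve $\Sigma_0$ over $R_n$. Define Higgs fields on $\Sigma_0$ using
its dualizing sheaf.

Suppose that some nonzero Higgs field has square zero, and let $t_n\to0$. Let
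$\Phi_\eta$ be its residue at $\eta$ in the frame $h_\eta$. The residues
determine the field, so we may scale them to be integral and not all zero
after reduction. Along an edge,
$$
 \Phi_{\eta'}=-J^{-1}D\,\Phi_\eta\,D^{-1}J .
$$
Conjugation by $D$ multiplies the entries above the diagonal by positive
powers of $t_n$, and those below it by negative powers. So
$\overline\Phi_\eta$ and $\overline\Phi_{\eta'}$ are upper triangular. Having
square zero, they are strictly upper triangular. This holds on the legs by
definition. On each line, the reduced residues at $0$ and $\infty$ are
therefore a strictly upper and a strictly lower triangular matrix of square
zero. By the residue theorem their sum lies in $\nn(H_n)$. By
Lemma~\ref{lem:three} all reduced residues vanish, a contradiction.

Put $s:=t_{n+1}$. Deform the pointed curve $\Sigma_0$ over $R_n[[s]]$, with
local equation $xy=s$ at each node. This is done by patching modulo each
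power of $s$ and applying Grothendieck's existence theorem, and the result is
smooth over $R_{n+1}$. The $SL_n$-bundle extends in the same way, since the
obstructions lie in $H^2$ of a coherent sheaf on a curve over an affine base.
The flags extend by smoothness. If the result were not good over $R_{n+1}$,
we could let $s\to0$ and rescale to obtain a nonzero Higgs field of square
zero on a fibre of $\Sigma_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:maps}}

When $g>0$ the trivial bundle is never good. We start instead from a good
bundle, and change it at one point $y$ until it is trivial. To keep the
solutions real during each elementary change, we impose some of the Schubert
conditions at points near $y$. Imposing conditions one at a time in this way
follows~\cite{So}.

We use the composition law for the numbers $\delta$ (see~\cite{Ber} for $g=0$
and~\cite{Go} in general):
\begin{multline}\label{eq:comp}
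 \delta(q;\alpha^1,\dots,\alpha^k,\alpha,\beta)\\
 =\sum_{d\geq0,\ \gamma}\delta(q-d;\alpha^1,\dots,\alpha^k,\gamma)\,
 \delta_0(d;\beta,\alpha,\gamma^\vee).
\end{multline}
Here $\delta_0$ refers to the trivial bundle on $\PP^1$,
$\gamma^\vee:=\{n+1-j\mid j\in\gamma\}$, and only problems with $\chi=0$
occur.

Consider a real flagged bundle with conditions $\alpha^1,\dots,\alpha^k$, and
a further real point $y$. A real flag in $E_y$ is \emph{full} if every
problem $(q;\alpha^1,\dots,\alpha^k,\gamma)$ with $\chi=0$ has $\delta$
nondegenerate real solutions. This is an open condition in the classical
topology.

\begin{thm}\label{thm:turn}
Suppose that $F$ is full, and that the real flag $F'$ differs from $F$ only
in its hyperplane. Any list of further nontrivial conditions can be imposed,
at suitable new real points with real flags, so that $F$ stays full. If the
list has at least $2mp+2$ members, then $F'$ can be made full as well.
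\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
We may assume $g\geq1$. The proof of Theorem~\ref{thm:bundles} gives a good
real bundle $E$ with trivial determinant and one marked point $y$, whose flag
is full for the empty list of conditions.

A chain~\eqref{eq:chain} puts a flag in the fibre of each $E_j$ at $y$.
Fullness does not depend on $j$. Indeed, matching subbundles that agree away
from $y$ matches the problems, the sheaves $\TT$, and the numbers $\delta$;
this is the shift operation of~\cite{Be}. Call two chains \emph{adjacent} if
they differ only for $j$ in one class $b$ modulo $n$. Their flags in
$E_{b+1}$ then differ only in the hyperplane, so Theorem~\ref{thm:turn}
applies to them.

By Proposition~\ref{prop:etale}, $E$ has no subbundle of positive degree, so
it is semistable. Hence $E(2gy)$ is globally generated, and $n-1$ general
real sections give an exact sequence
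$$
 0\to\OO_\Sigma^{n-1}\to E(2gy)\to\OO_\Sigma(2gny)\to0 .
$$
Since $H^1(\OO_\Sigma(2gy))=0$, the section $1$ of the quotient lifts to
$E(4gy)$. So $E(4gy)$ contains a trivial bundle of rank $n$, with quotient of
length $4gn$ supported at $y$. Extend this trivial bundle to a real chain.
By the Bruhat decomposition of $SL_n(\RR((z)))$, this chain is joined to the
original one by a sequence of adjacent real chains. Its length is bounded in
terms of $g$ and $n$, as only finitely many relative positions can occur.

The number of nontrivial conditions is at least $nq/(mp)+1-g$. For large $q$
we can therefore apply Theorem~\ref{thm:turn} at each step of the sequence,
using up all the conditions. Taking the trivial condition at $y$, we obtain
$\delta$ nondegenerate real maps. They persist when the real flags are moved
slightly into general position.

For $q$ beyond a bound depending only on $g,m,p$, the space of maps
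$\Sigma\to{\bf G}$ of degree $q$ is irreducible and generically reduced of
dimension $nq+mp(1-g)$ \cite[Theorem~4.28]{BDW}. By Kleiman's
theorem~\cite{Kl}, all solutions for general flags are then nondegenerate.
So there are at most $\delta$, and we have found them all.
\end{proof}

We prepare for Theorem~\ref{thm:turn}. For lines $u,v$ in the plane
$\Pi:=\langle e_{n-1},e_n\rangle$, define flags by taking successive spans in
the lists
$$
 F^u:\ e_1,\dots,e_{n-2},u,\Pi,\qquad\qquad
 \check F^v:\ v,\Pi,e_{n-2},\dots,e_1 .
$$
They are opposite exactly when $u\neq v$. Put $u_0:=\langle e_{n-1}\rangle$
and $u_1:=\langle e_n\rangle$. Given a flag $H$, let ${\mathcal B}(u,v)$ be
the trivial bundle on $\PP^1$ with flags $F^u,H,\check F^v$ at $0,1,\infty$.

\begin{lemma}\label{lem:bubble}
There is a real flag $H$ with the following properties.
\begin{enumerate}
\item[(i)] For real $v$ near $u_1$, the bundle ${\mathcal B}(u_0,v)$ is good,
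and its problems with $\chi=0$ have only real solutions. The same holds for
${\mathcal B}(u_1,v)$ if also $v\neq u_1$.
\item[(ii)] For ${\mathcal B}(u_1,u_1)$, a problem with $\chi<0$ and degree
$d>0$ has no solutions.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that (ii) holds for general $H$. Omit the point $1$ from
${\mathcal B}(u_1,u_1)$. The only Higgs fields are then the multiples of
$N\,dz/z$. By Lemma~\ref{lem:tangent}, the maps $M$ of degree $d$ with
$M(0)$ and $M(\infty)$ in cells $\beta$ and $\beta'$ form a variety of the
expected dimension $nd+|\beta|+|\beta'|-mp$, away from those with
$e_n\in M(z)\subset\ker N$ for all $z$. The latter are maps to the
Grassmannian of $(p-1)$-planes in $\langle e_1,\dots,e_{n-2}\rangle$. They
meet cells for opposite flags, of dimensions $|\beta|-m+1$ and
$|\beta'|-p+1$. By the same lemma, their dimension is the expected one above
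plus $1-2d$. As $d>0$, Kleiman's theorem gives (ii).

Now let $H$ be the flag of $h_n(I+\Xi)$, where $\Xi$ is strictly lower
triangular and its entries are new variables $t_n,\dots,t_r$. This flag is
generic over $\mathbb Q$. Special matrices reduce to special matrices, so
letting $t_r,\dots,t_n\to0$ in turn shows that Lemma~\ref{lem:three} holds
for $H$ over $R_r$. In particular ${\mathcal B}(u_0,u_1)$ is good.

We claim that ${\mathcal B}(u_1,v)$ is good over $R_r((\epsilon))$, where
$v=\langle e_n+\epsilon e_{n-1}\rangle$. Otherwise let $\epsilon\to0$. The
residues at $0$ and $\infty$ have the block forms
$$
 A=\begin{pmatrix}A^\flat&X\\0&aN_0\end{pmatrix},\quad
 B=\begin{pmatrix}B^\flat&0\\Y&bN_\epsilon\end{pmatrix},\quad
 \text{where }
 N_\epsilon:=\begin{pmatrix}\epsilon&-\epsilon^2\\1&-\epsilon\end{pmatrix}.
$$
Their sum $C\in\nn(H)$ is nonzero. Scale it to be integral with
$\overline C\neq0$. Then $A^\flat,B^\flat,X,Y,a+b$, and $b\epsilon$ are
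integral. If $b$ is integral, then $\overline C$ satisfies (I). If not, then
$A^2=B^2=0$ gives $\overline XN_0=0$ and $N_0\overline Y=0$. So $e_n$ is an
eigenvector of the nilpotent matrix $\overline C$, which forces
$\overline{b\epsilon}=0$, and $\overline C$ satisfies (II). Both cases are
impossible, which proves the claim.

By Proposition~\ref{prop:etale} and Theorem~\ref{thm:split}, all solutions
for these two bundles are rational. Let $K$ be a real closure of the fraction
field of $R_r$. In $K((\epsilon))$ we may order $\epsilon$ as an infinitesimal
of either sign. Being good with only real solutions is an open semialgebraic
condition, so (i) holds over $K$. Tarski's transfer principle gives a flag
over $\RR$ satisfying (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:turn}]
Choose a real coordinate $z$ and a real frame of $E$ near $y$ such that
$F=F^{u_0}$ and $F'=F^{u_1}$. Put
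$$
 \Delta(t):=\diag(t,t^2,\dots,t^{n-2},t^{n-1},t^{n-1}),\qquad
 T:=\diag(1,\dots,1,\tau).
$$
We impose one new nontrivial condition $\alpha$ at $z=s$, with flag
$\Delta(t)TH$. Here $H$ comes from Lemma~\ref{lem:bubble}, and $\tau,t,s>0$
are chosen small, in that order. Both $\Delta(t)$ and $T$ fix $F$ and $F'$.
As $\tau\to0$, we have $Tw\to u_0$ for a line $w\neq u_1$ in $\Pi$, and
$T^{-1}w\to u_1$ for $w\neq u_0$.

For $P\in{\bf G}$, set $\kappa(P):=\lim_{t\to0}\Delta(t)^{-1}P$ and
$\check\kappa(P):=\lim_{t\to0}\Delta(t)P$. Let $Z$ be the component of the
fixed locus of $\Delta$ containing the coordinate plane indexed by $\gamma$.
It is a point or a copy of $\PP(\Pi)$. There are three types of $\gamma$:
$$
\begin{array}{c|c|c|c}
 \text{type}&\gamma\cap\{n-1,n\}&\Omega^\circ_\gamma F^u&
   \Omega^\circ_{\gamma^\vee}\check F^v\\ \hline
 \text{(a)}&\text{neither or both}&\kappa^{-1}(Z)&\check\kappa^{-1}(Z)\\
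 \text{(b)}&\{n-1\}&\kappa^{-1}(u)&\check\kappa^{-1}(Z-v)\\
 \text{(c)}&\{n\}&\kappa^{-1}(Z-u)&\check\kappa^{-1}(v)
\end{array}
$$

\smallskip\noindent\emph{Gluing.}
Let $u\in\{u_0,u_1\}$. Let $S$ be a real subbundle satisfying the old
conditions, and let $M\colon\PP^1\to{\bf G}$ be a real map with
$M(0)\in\Omega^\circ_\beta F^u$ and $M(1)\in\Omega^\circ_\alpha H$. Assume
that both have $H^1(\TT)=0$, so that they vary in smooth families, and that
$\kappa(S_y)=\check\kappa(P)$, where $P:=TM(\infty)$. An invariant affine
chart about this fixed point has coordinates $\xi_+,\xi_0,\xi_-$ of positive,
zero, and negative weight. The equation $S_y=\Delta(t)P$ reads
$$
 \xi_+(S_y)=t^*\xi_+(P),\qquad \xi_0(S_y)=\xi_0(P),\qquad
 \xi_-(P)=t^*\xi_-(S_y),
$$
where each $t^*$ is a positive power of $t$. Call $(S,M)$ a \emph{simple
pair} if it is a simple solution of this system at $t=0$.

A simple pair deforms to a simple real solution for small $t$. Then
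$(S,\Delta(t)TM)$ is a nondegenerate solution on the nodal curve obtained by
joining $y\in\Sigma$ to $\infty\in\PP^1$. This curve is the limit of $\Sigma$
as $s\to0$, with coordinate $z/s$ on $\PP^1$. By
Lemma~\ref{lem:tangent}(i), we obtain a nondegenerate real solution on
$\Sigma$ for small $s$. Distinct pairs give distinct solutions.

\smallskip\noindent\emph{The induction.}
Consider two statements about the problems with $\chi=0$ and condition
$\gamma$ at $y$.
\begin{enumerate}
\item[$(A_c)$] If $\gamma$ has type (c) and $|\gamma|<c$, then no
nondegenerate solution for $F$ has $\kappa(S_y)=u_1$.
\item[$(B_c)$] If $\gamma$ has type (b) and $|\gamma|<c$, then there are
$\delta$ nondegenerate real solutions for $F'$.
\end{enumerate}
Both are vacuous for $c=0$, and independent of $c$ once $c>mp$. If $F$ is
full and both hold for $c=mp+1$, then the table shows that $F'$ is full. So
it suffices to prove three things about imposing $\alpha$: that $F$ stays
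full, that $(A_c)$ becomes $(A_{c+1})$, and that $(B_c)$ becomes $(B_{c+1})$
provided $(A_{mp+1})$ holds.

We prove the first and third together. Fix the new condition $\beta$ at $y$.
For the first take $u=u_0$. For the third take $u=u_1$, with $\beta$ of type
(b) and $|\beta|\leq c$. For each term $(d,\gamma)$ of~\eqref{eq:comp} we
find as many simple pairs as that term counts. Different terms give different
pairs, since $d$ and $Z$ determine $\gamma$.

If $\gamma$ has type (a), pair each old nondegenerate solution $S$ with each
solution $M$ of $(d;\beta,\alpha,\gamma^\vee)$ for ${\mathcal B}(u,v)$, where
$v$ is as in Lemma~\ref{lem:bubble}(i).

If $\gamma$ has type (c), first choose an old nondegenerate solution $S$ for
$F$. Then $v:=T^{-1}\kappa(S_y)$ is near $u_1$. When $u=u_1$, we have
$v\neq u_1$ by $(A_{mp+1})$. So Lemma~\ref{lem:bubble}(i) provides $\delta_0$
real maps $M$ for ${\mathcal B}(u,v)$.

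If $\gamma$ has type (b), first choose one of the $\delta_0$ real solutions
$M$ for ${\mathcal B}(u,v)$. Here we take $v=u_1$ if $u=u_0$, and a fixed
$v\neq u_1$ near $u_1$ if $u=u_1$. Put $w:=\check\kappa(M(\infty))$. We need
$\delta$ old nondegenerate real solutions for the flag $F^{Tw}$. If
$w\neq u_1$, this flag is near $F$, and so it is full. If $w=u_1$, then
$u=u_1$, and $M$ solves a problem with $\chi=-1$ for
${\mathcal B}(u_1,u_1)$. By Lemma~\ref{lem:bubble}(ii), $d=0$. Then
$|\gamma|=|\beta|-(mp-|\alpha|)<c$, and $(B_c)$ applies.

In each case the system at $t=0$ is triangular. One member of the pair is a
nondegenerate solution of its own problem, and given that member, so is the
other. Hence the pairs are simple.

Finally we prove $(A_{c+1})$. Let $u=u_0$, and let $\beta$ have type (c) with
$|\beta|\leq c$. We have constructed all the new nondegenerate solutions, so
by continuity it is enough to show that $\kappa(M(0))\neq u_1$ for each pair
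above. Otherwise $M$ solves a problem with $\chi=-1$ for
${\mathcal B}(u_1,v)$. If $\gamma$ has type (a) or (b), this holds for all
$v$ near $u_1$, contradicting Lemma~\ref{lem:bubble}(i) and
Proposition~\ref{prop:etale}. If $\gamma$ has type (c), it holds for
$v=T^{-1}\kappa(S_y)$, and we get the same contradiction unless
$\kappa(S_y)=u_1$. In that case Lemma~\ref{lem:bubble}(ii) gives $d=0$. Then
$|\gamma|<c$, which contradicts $(A_c)$.
\end{proof}

\section{Further Remarks}

In genus zero, the curve $\Sigma_0$ in the proof of Theorem~\ref{thm:good}
may be taken to be a chain. It is smoothed by $\PP^1$ with marked points
$0,\infty$, and $x_j=s^j$. The $j$th line has coordinate $z/s^j$, and the
trivial bundle has the required gluing maps in the frames $D^{-j}$. Now order
each $t_i$ as a positive infinitesimal relative to its predecessors. Since
reality of all solutions is a semialgebraic condition, we obtain explicit
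data.

\begin{cor}
Fix $k$ and $n$, and choose real numbers
$1\gg t_1\gg\cdots\gg t_{n+1}>0$, each sufficiently small in terms of the
earlier ones. Put $x_j=t_{n+1}^{\,j}$ and $F^j=D^{-j}H_n$. Then every problem
with $\chi=0$ for maps $\PP^1\to{\bf G}$ has exactly $\delta$ solutions, all
real.
\end{cor}

With $k=0$, Theorem~\ref{thm:bundles} applies to the finite sets of maximal
subbundles counted by Holla~\cite{Ho}: all of them can be real at once.

Two questions remain open. Our curves and marked points are close to
degenerate ones, and we do not know whether they may be prescribed in
advance, even when $g=0$ and $k>3$. Also, we have not determined the least
$q_0$. Below it, the number of isolated maps from a general curve can be
smaller than $\delta$, and we do not know whether these maps can always be
made real.

\end{document}
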